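\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\EX}{\mathbb E}
\newcommand{\PR}{\mathrm P}
\newcommand{\ind}[1]{\mathbf 1\{#1\}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}

\title{Optimal Trade-offs for Data-Dependent Near Neighbor Search\\ via Decoupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the trade-off between space and query time in approximate near neighbor search when the data structure may adapt to the data. Our model is a tree of arbitrary depth, fan-out, and contents, in which each routing decision may use everything stored on the path from the root. We show that, for data drawn independently from any distribution, such a tree can be simulated by data-independent filters. The loss in space and time is the word size times a polylogarithmic factor. It follows that the trade-off of Andoni, Laarhoven, Razenshteyn, and Waingarten, whose optimality was established for data-independent structures, is optimal for data-dependent trees along the entire curve. This remains true if the query algorithm receives $o(n)$ arbitrary bits about the $n$ data points for free.
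\end{abstract}

\section{Introduction}

Suppose we wish to store $n$ points of a high-dimensional space so that, given a query within distance $r$ of some point, we can quickly name a point within distance $cr$ of the query. Here $c>1$ is fixed. This task is known as $(c,r)$-approximate near neighbor search (ANN), and it arises in, e.g., information retrieval, clustering, and lattice sieving; see \cite{AIR} for a survey.

Much of the theory of ANN descends from locality-sensitive hashing \cite{IM} and its generalization to filters \cite{BDGL,Chr}. A typical filter stores the points whose inner product with a random vector exceeds one threshold, and is inspected by the queries whose inner product with that vector exceeds another. Andoni and Razenshteyn \cite{AR15} showed that better worst-case exponents result when the hashing adapts to the data. Combining the two ideas, Andoni, Laarhoven, Razenshteyn, and Waingarten \cite{ALRW} constructed a data-dependent tree for Hamming space of dimension $n^{o(1)}$ with space $n^{1+\rho_u+o(1)}$ and query time $n^{\rho_q+o(1)}$, for all $\rho_u,\rho_q\ge0$ with
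\begin{equation}\label{eq:curve}
c\sqrt{\rho_q}+(c-1)\sqrt{\rho_u}\ \ge\ \sqrt{2c-1}.
\end{equation}
In Euclidean space the same holds with $c^2$ in place of $c$.

Two lower bounds are particularly relevant here. The first, from \cite{ALRW} (see also \cite{Chr}), states that \eqref{eq:curve} is necessary for \emph{list-of-points} structures, whose filters are fixed before the data are seen. It covers the entire curve, but no data dependence. The second, from \cite{AR16}, allows data-dependent hash functions, provided that they have descriptions of $n^{1-\Omega(1)}$ bits. It concerns only the balanced point $\rho_u=\rho_q$. Both rely on the isoperimetric approach of \cite{MNP,OWZ}. In the cell-probe model, tight space bounds are known for one and two probes \cite{PTW,ALRW}. Further results treat dynamic structures of low contention \cite{PTW} and decision trees for $\ell_\infty$ \cite{ACP}.

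To the best of our knowledge, it has remained open whether data dependence can improve on \eqref{eq:curve}, even for trees of the kind that attain it. The difficulty is that such a tree has room for many copies of the data set. A node can be tailored to individual points, and a long path can accumulate a detailed description of many of them. Its partitions therefore need not have short descriptions.

\paragraph*{Contributions:}
We settle this question for trees. Our main result is a simulation theorem: on independent data, from any distribution and for any notion of similarity, a data-dependent tree can be replaced by data-independent filters of nearly the same cost. We place no restriction on depth, fan-out, computation, or the complexity of the partitions. The tree pays only for the words it stores and the words it reads. As a consequence, \eqref{eq:curve} is necessary for all such trees.

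The proof builds the tree on a \emph{fictitious} data set, and inserts the real points at those nodes that would have revealed information about them. The principle that few bits can depend on only a few of many independent inputs is familiar from direct-sum arguments \cite{BJKS} and from presampling \cite{Unruh,CDGS}. The truncation of likelihood ratios resembles the substate theorem \cite{JRS}, and we use the heavy-path decomposition of \cite{ST}. The new ingredient is a truncation whose loss is linear in the relative entropy and whose moment bound does not deteriorate along a path.

\paragraph*{Notation:}
We write $[n]=\{1,\dots,n\}$ and $z_+=\max(z,0)$, and $\ind{\cdot}$ is the indicator of an event. Logarithms to the bases $e$ and $2$ are $\ln$ and $\log$. Relative entropy $D(\cdot\|\cdot)$ and mutual information $I(\cdot\,;\cdot)$ are measured in nats. For $X=(X_1,\dots,X_n)$ we set $X_{<i}=(X_1,\dots,X_{i-1})$.

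\section{Problem statement and the search tree model}

Let $\cX$ and $\cQ$ be finite sets of points and queries. Their cardinalities do not enter our bounds. The data are $X=(X_1,\dots,X_n)\in\cX^n$. All parties have free access to a finitely supported random string $R$, which is independent of the data.

\vspace{0.5em}
{\bf Search trees.} A search tree with parameters $(S,w,h)$ operates as follows.

{\bf Step 1:} From $(R,X)$, an arbitrary procedure produces a \emph{header} of $h$ bits and an ordered rooted tree with at most $S$ nodes. Each node holds a word of $w$ bits.

{\bf Step 2:} The \emph{address} of a node is the sequence of child positions leading to it. Its \emph{view} consists of $R$, the header, its address, and all words on the path from the root to the node, both ends included.

{\bf Step 3:} A query $q\in\cQ$ visits the root. At every visited node, a fixed but arbitrary function of $q$ and the view selects the children to be visited, and \emph{reports} at most one index in $[n]$.

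\vspace{0.5em}
The query time is the number of visited nodes. Reading the header is free, and so is checking the reported points. A search tree solves $(c,r)$-ANN if the following holds for all data and all queries having a data point within distance $r$: with probability at least $2/3$ over $R$, some reported point is within distance $cr$ of the query.

Now let $\mu$ be a distribution on $\cX$, w.l.o.g.\ with full support, and let the $X_i$ be i.i.d.\ with law $\mu$. For fixed $x\in\cX$ and $q\in\cQ$, define
\[
t(q)=\EX[\text{number of nodes visited by }q],\qquad
p(x,q)=\frac1n\sum_{i=1}^n\PR[\,q\text{ reports }i\mid X_i=x\,].
\]
Thus $p(x,q)$ is the probability of finding $x$ when it is placed at a random position among random points. We compare search trees with the following data-independent structures, which are the list-of-points structures of \cite{ALRW}.

\begin{definition}
A \emph{filter family} is a random finite list $\Phi$ of pairs $(A,Q)$, with $A\subseteq\cX$ and $Q\subseteq\cQ$, that is independent of the data. The bucket of $(A,Q)$ stores the indices $i$ with $X_i\in A$, and it is scanned by the queries in $Q$. We say that $x$ and $q$ \emph{collide} if $x\in A$ and $q\in Q$ for some $(A,Q)\in\Phi$.
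\end{definition}

\paragraph*{Scope of the model:}
A long record, such as a list of cluster centers, is stored along a path and is paid for when it is read. A table is a node with many children, and a forest is a tree with one extra root. Hence filter families are search trees. Up to the rounding of stored real numbers, so are $k$-d trees, spill trees, hierarchical clusterings in which each node selects the children to be probed, and the structures of \cite{AR15,ALRW}.

The restriction is that a decision in one branch cannot use words read in another. This excludes searches with a priority queue shared among branches, and walks on graphs whose nodes are reached along many paths. We do not prove a general cell-probe lower bound. Some restriction is in fact needed, as McCauley \cite{McC} beats \eqref{eq:curve} at near-linear space by function inversion, which repeatedly consults one shared copy of the data.

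\section{Simulation guarantees}

Throughout, we assume $S\ge n\ge2$. This is no loss, as $S$ is only an upper bound on the size of the tree. Set
\begin{equation}\label{eq:params}
M=S^{1+2\log S},\qquad m=\lceil\log(8Mn)\rceil,\qquad K=10\,m\ln(2^wS^2),
\end{equation}
so that $K=O((w+\log S)\log^2S)$.

\begin{theorem}\label{thm:sim}
For every distribution $\mu$ and every search tree with parameters $(S,w,h)$, there are a filter family $\Phi$ and a function $\epsilon\colon\cX\to[0,1]$ with $\sum_x\mu(x)\epsilon(x)\le3h/n$ such that the following hold.

{\it i.} (Space.) $\ \EX|\Phi|\le4S\ $ and $\ \EX\sum_{(A,Q)\in\Phi}n\mu(A)\le KS$.

{\it ii.} (Time.) For every $q\in\cQ$,
\[
\EX\sum_{(A,Q)\in\Phi}\ind{q\in Q}\le4t(q),\qquad
\EX\sum_{(A,Q)\in\Phi}\ind{q\in Q}\,n\mu(A)\le Kt(q).
\]

{\it iii.} (Success.) For every $x\in\cX$ and $q\in\cQ$,
\[
\PR[\,x\text{ and }q\text{ collide}\,]\ \ge\ \frac12\Big(p(x,q)-\epsilon(x)-\frac{5t(q)}n\Big).
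\]
\end{theorem}
\begin{proof}
See Appendix A.
\end{proof}

Since $n\mu(A)$ is the expected size of a bucket, parts {\it i} and {\it ii} say that the filters use $O(KS)$ space and $O(Kt(q))$ time in expectation. We discuss the two error terms in part {\it iii} in turn.

\paragraph*{The case without a header:}
For $h=0$ we have $\epsilon=0$, and the guarantee holds for each individual pair $(x,q)$. The remaining term cannot be dropped below the order $t(q)/n$ that blind guessing provides, and it vanishes for sublinear query time. Neither a metric nor a query distribution appears in the theorem. It therefore applies to any random instance, including those used for set similarity search in \cite{AK}.

\paragraph*{The case with a header:}
A header of $o(n)$ bits changes the average success probability by $o(1)$. This is sharp up to a logarithmic factor. On the random instance of Sec.~\ref{sec:tradeoff}, the first $O(\log n)$ coordinates of all points fit into a header of $O(n\log n)$ bits, and they allow the root to report the near neighbor with high probability.

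The intuition behind the factor $K$ is as follows. As a query descends, the words it reads may gradually reveal a given point $X_i$. Until this happens, the routing is essentially independent of $X_i$, and could equally well have been produced from other data. Once it has happened, we may as well regard $X_i$ as found. It thus suffices to store $X_i$ at the nodes where it is revealed. A word of $w$ bits reveals about $w$ points on average, so the resulting buckets are small.

\section{The time--space trade-off}\label{sec:tradeoff}

Let $\pi$ be a distribution on $\cX\times\cQ$ with marginals $\mu$ and $\nu$. In the associated random instance, the data are i.i.d.\ with law $\mu$, an index $J\in[n]$ is chosen uniformly, and the query is drawn from $\pi$ conditionally on $X_J$. A search tree reports $J$ with probability $\delta=\EX_{(x,q)\sim\pi}\,p(x,q)$. Let $t=\EX_{q\sim\nu}\,t(q)$ be its expected time on a query that is independent of the data. Any time bound valid for all queries also bounds $t$.

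\begin{theorem}\label{thm:trade}
Let $a,b\ge1$ satisfy $1/a+1/b\ge1$, and suppose that
\begin{equation}\label{eq:hyper}
\pi(A\times Q)\le\mu(A)^{1/a}\,\nu(Q)^{1/b}\quad\text{for all }A\subseteq\cX,\ Q\subseteq\cQ .
\end{equation}
Then every search tree with parameters $(S,w,h)$ satisfies
\[
\delta\ \le\ \frac{3h+5t}{n}+2K\,t^{1/b}\,(S/n)^{1-1/b}\,n^{1-1/a-1/b}.
\]
\end{theorem}

\begin{corollary}\label{cor:ann}
Fix $c>1$ and $\rho_u,\rho_q\ge0$. Let $d=\omega(\log n)$, $\gamma=((\log n)/d)^{1/4}$, and $r=(1-\gamma)d/(2c)$. Suppose that, for infinitely many $n$, a search tree solves $(c,r)$-ANN in the Hamming cube $\{\pm1\}^d$ with
\[
S\le n^{1+\rho_u+o(1)},\qquad w\le n^{o(1)},\qquad h=o(n),
\]
and with expected query time at most $n^{\rho_q+o(1)}$. Then \eqref{eq:curve} holds.
\end{corollary}
\begin{proof}
Both statements are proved in Appendix B.
\end{proof}

On the cube, a ratio $c$ of Euclidean distances is a ratio $c^2$ of Hamming distances. Cor.~\ref{cor:ann} therefore also gives the Euclidean trade-off, with $c^2$ in place of $c$. In both spaces it matches the trees constructed in \cite{ALRW}.

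\paragraph*{Comparison with earlier bounds:}
At the balanced point, Cor.~\ref{cor:ann} gives $\rho_q\ge1/(2c-1)$. This is the exponent of \cite{AR16}, now obtained by charging for the words read instead of bounding the description length. At near-linear space it gives $\rho_q\ge(2c-1)/c^2$, and at query time $n^{o(1)}$ it gives space $n^{c^2/(c-1)^2-o(1)}$. The bound along the curve is the one proved in \cite{ALRW} for data-independent structures. For $c=2$ in Euclidean space, for example, no data-dependent tree of near-linear size has a query exponent below $7/16$. On random data, thresholding inner products with random vectors thus achieves the best exponents available to any search tree.

\section*{Appendix A: Proof of Thm.~\ref{thm:sim}}

We begin with the truncation lemma. It removes from a distribution $s$ a mass proportional to $D(s\|\bar s)$, and leaves a likelihood ratio whose $m$th moment is at most \emph{one}. This is why the lemma can be applied at every node of an arbitrarily long path.

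\begin{lemma}\label{lem:trunc}
Let $s,\bar s$ be distributions on a finite set with $D=D(s\|\bar s)<\infty$. Put $L=s/\bar s$, and let $\bar\EX$ denote expectation under $\bar s$.

{\it i.} For every integer $m\ge2$, the function $L'=e^{-6mD}\min(L,1+1/m)$ satisfies
\[
0\le L'\le L,\qquad \bar\EX[L'^{\,m}]\le1,\qquad 1-\bar\EX L'\le10mD .
\]

{\it ii.} The function $L'=\min(L,2)$ satisfies $1-\bar\EX L'\le4D$.
\end{lemma}
\begin{proof}
Let $\eta(z)=z\ln z-z+1$, so that $D=\bar\EX\,\eta(L)$. We have $\eta(1)=\eta'(1)=0$ and $\eta''\ge1/2$ on $(0,2]$. Hence $\eta(z)\ge(z-1)^2/4$ on $[0,2]$. By convexity, $\eta(z)/(z-1)$ is increasing for $z>1$. It follows that, for every $k\ge1$ and $z\ge0$,
\begin{equation}\label{eq:eta}
(z-1-1/k)_+\le4k\,\eta(z).
\end{equation}
Taking $k=1$ proves {\it ii}.

For {\it i}, put $L_0=\min(L,1+1/m)$. By \eqref{eq:eta}, $0\le1-\bar\EX L_0\le4mD$. Moreover, $(L_0-1)^2\le4\eta(L_0)\le4\eta(L)$. The second derivative of $z^m$ is at most $em^2$ on $[0,1+1/m]$, so Taylor's theorem gives
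\[
\bar\EX[L_0^m]\le1+m\,\bar\EX(L_0-1)+\frac{em^2}2\,\bar\EX(L_0-1)^2\le1+2em^2D\le e^{6m^2D}.
\]
Thus $\bar\EX[L'^{\,m}]\le1$. Finally, $1-\bar\EX L'\le(1-\bar\EX L_0)+(1-e^{-6mD})\le10mD$.
\end{proof}

\paragraph*{Step 1: Few addresses.}
Append to each word the number of children of the node and the position of a child with the largest subtree. The resulting \emph{symbol} takes at most $2^wS^2$ values. Reorder the children so that this child comes first, keeping the order of the others. The original view of a node can be recovered from its new address and the symbols on its path. The behavior of the queries is therefore unchanged.

Passing to a child other than the first at least halves the size of the subtree. Hence every address belongs to the set $\cV$ of sequences of length less than $S$, with entries in $[S-1]$, of which at most $\log S$ differ from $1$. Such a sequence is determined by its length and at most $\log S$ pairs (location, value). Thus $|\cV|\le S\cdot(S^2)^{\log S}=M$. The set $\cV$ is closed under taking prefixes.

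We regard the header as the symbol of a formal node $\circ$ that precedes the root. For $v\in\cV$, let $v^-$ be the parent of $v$, which is $\circ$ when $v$ is the root. For $v\in\cV\cup\{\circ\}$, let $B_v$ be the symbol at $v$, with a fixed default value if the tree has no node there. Write $B_{\preceq v}$ for the list of symbols from $\circ$ to $v$, and $B_{\prec v}$ for the same list without $B_v$.

For $v\in\cV$, let $E_v$ be the event that node $v$ exists, and let $Q_v$ be the set of queries that visit it. Both are determined by $(R,B_{\prec v})$. The index $j_v(q)$ reported at $v$, if any, is determined by $(q,R,B_{\preceq v})$. We have
\begin{equation}\label{eq:costs}
\sum_{v\in\cV}\PR[E_v]\le S,\qquad\sum_{v\in\cV}\PR[q\in Q_v]=t(q).
\end{equation}

\paragraph*{Step 2: Decoupling one point from the tree.}
Fix $i\in[n]$ and $x\in\cX$, and put $Y_i=(R,X_{<i})$. For $v\in\cV\cup\{\circ\}$, let $\bar s_{v,i}$ be the conditional law of $B_v$ given $(Y_i,B_{\prec v})$. Let $s^x_{v,i}$ be its conditional law given, in addition, $X_i=x$. Where the latter conditioning has probability zero, set $s^x_{v,i}=\bar s_{v,i}$. Since $\mu(x)>0$, the relative entropy $D^x_{v,i}=D(s^x_{v,i}\|\bar s_{v,i})$ is finite.

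Apply Lemma~\ref{lem:trunc} to this pair, using part {\it i} with $m$ from \eqref{eq:params} if $v\in\cV$, and part {\it ii} if $v=\circ$. Call the two resulting functions $L^x_{v,i}$ and $L'^{\,x}_{v,i}$, and denote the removed mass by
\[
\kappa^x_{v,i}=1-\sum_\beta\bar s_{v,i}(\beta)\,L'^{\,x}_{v,i}(\beta)\in[0,1],
\]
where $\beta$ ranges over the symbols. Note that $\kappa^x_{v,i}$ is a function of $(Y_i,B_{\prec v})$. Define
\[
W^x_{v,i}=\prod_{u\preceq v}L'^{\,x}_{u,i}(B_u),\qquad
\Theta_{v,i}=\prod_{u\preceq v}\frac{L'^{\,X_i}_{u,i}(B_u)}{L^{X_i}_{u,i}(B_u)},
\]
where both products include $u=\circ$. The denominators are almost surely positive. The weights $\Theta_{v,i}$ lie in $[0,1]$ and are nonincreasing along every path.

For every function $f$, we claim that
\begin{equation}\label{eq:change}
\EX\big[\Theta_{v,i}\,f(Y_i,B_{\preceq v})\,\big|\,X_i=x\big]=\EX\big[W^x_{v,i}\,f(Y_i,B_{\preceq v})\big].
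\end{equation}
Indeed, $Y_i$ is independent of $X_i$. Given $Y_i$, both sides assign to a list of symbols $(\beta_u)_{u\preceq v}$ the weight $\prod_{u\preceq v}\bar s_{u,i}(\beta_u)L'^{\,x}_{u,i}(\beta_u)$. On the right-hand side of \eqref{eq:change}, the tree is built from random data, and $x$ is merely a parameter.

By the definition of $\kappa^x_{v,i}$, for $v\in\cV$,
\begin{equation}\label{eq:drop}
\EX\big[W^x_{v^-,i}-W^x_{v,i}\,\big|\,Y_i,B_{\prec v}\big]=W^x_{v^-,i}\,\kappa^x_{v,i}.
\end{equation}
Conditioning successively along the path and using Lemma~\ref{lem:trunc}, we get $\EX[(W^x_{v,i})^m]\le2^m$, where the factor $2^m$ comes from the header. Consequently, for all $v\in\cV\cup\{\circ\}$,
\begin{equation}\label{eq:tail}
\EX\big[(W^x_{v,i}-4)_+\big]\le4^{1-m}\,2^m=4\cdot2^{-m}.
\end{equation}

\paragraph*{Step 3: Each node reveals few points.}
Fix $v\in\cV$ and a value $z$ of $Z=(R,B_{\prec v})$. The chain rule for mutual information, applied to the conditional law given $Z=z$, yields
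\[
\sum_{i=1}^n\EX\big[D^{X_i}_{v,i}\,\big|\,Z=z\big]
=\sum_{i=1}^nI(B_v;X_i\mid X_{<i},Z=z)
=I(B_v;X\mid Z=z)\le\ln(2^wS^2).
\]
This does not require the $X_i$ to be independent given $Z$. Let $g\ge0$ be any function of $Z$. Using \eqref{eq:change} at $v^-$, followed by $\Theta_{v^-,i}\le1$ and $\kappa^x_{v,i}\le10mD^x_{v,i}$, we obtain
\begin{equation}\label{eq:budget}
\sum_{i=1}^n\sum_x\mu(x)\,\EX\big[g\,W^x_{v^-,i}\,\kappa^x_{v,i}\big]
=\sum_{i=1}^n\EX\big[g\,\Theta_{v^-,i}\,\kappa^{X_i}_{v,i}\big]\le K\,\EX g .
\end{equation}
For the header, define $\epsilon(x)=\frac1n\sum_i\EX\,\kappa^x_{\circ,i}$. Part {\it ii} of Lemma~\ref{lem:trunc} and the chain rule give
\[
\sum_x\mu(x)\epsilon(x)\le\frac4n\,I(B_\circ;X\mid R)\le\frac{4h\ln2}n\le\frac{3h}n .
\]

\paragraph*{Step 4: The filters.}
For $v\in\cV$ and $x\in\cX$, let
\[
\alpha_v(x)=\frac1{4n}\sum_{i=1}^n\min\big(4,W^x_{v^-,i}\big)\,\kappa^x_{v,i}\ \in[0,1].
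\]
This is a function of $(R,X)$. Independently for each $v\in\cV$, draw a Poisson number, with mean $4$, of independent triples $(R',X',U)$. Here $(R',X')$ is a copy of $(R,X)$ that is independent of the real data, and $U$ is independent and uniform on $[0,1]$. For each triple, build the tree from $(R',X')$. If it has a node at $v$, add to $\Phi$ the pair
\[
A=\{x\in\cX:\alpha_v(x)>U\},\qquad Q=Q_v,
\]
with $\alpha_v$ and $Q_v$ evaluated at $(R',X')$. By construction, $\Phi$ is independent of the data.

By \eqref{eq:costs}, we have $\EX|\Phi|=4\sum_v\PR[E_v]\le4S$, and the expected number of filters with $q\in Q$ is $4t(q)$. Next, \eqref{eq:budget} with $g$ the indicator of $E_v$ gives
\[
\EX\sum_{(A,Q)\in\Phi}n\mu(A)=4n\sum_{v\in\cV}\sum_x\mu(x)\,\EX\big[\ind{E_v}\,\alpha_v(x)\big]\le K\sum_{v\in\cV}\PR[E_v]\le KS.
\]
The same computation with $g=\ind{q\in Q_v}$ gives the second bound in part {\it ii}. This proves parts {\it i} and {\it ii} of the theorem.

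\paragraph*{Step 5: The collision probability.}
Fix $x$ and $q$. The number of filters with $x\in A$ and $q\in Q$ is Poisson with mean
\[
\Lambda=\frac1n\sum_{i=1}^n\sum_{v\in\cV}\EX\Big[\ind{q\in Q_v}\min\big(4,W^x_{v^-,i}\big)\,\kappa^x_{v,i}\Big].
\]
Suppose that $q$ reports $i$ at a node $v^*$. Then $q$ visits every node on the path from the root to $v^*$. Along this path,
\[
1=(1-\Theta_{\circ,i})+\sum_{\circ\ne v\preceq v^*}(\Theta_{v^-,i}-\Theta_{v,i})+\Theta_{v^*,i}.
\]
Terms of these forms are nonnegative at every address. Therefore
\[
\ind{q\text{ reports }i}\le(1-\Theta_{\circ,i})
+\sum_{v\in\cV}\ind{q\in Q_v}(\Theta_{v^-,i}-\Theta_{v,i})
+\sum_{v\in\cV}\ind{q\in Q_v,\ j_v(q)=i}\,\Theta_{v,i}.
\]
Take the expectation given $X_i=x$, apply \eqref{eq:change} and \eqref{eq:drop}, and average over $i$. This yields
\[
p(x,q)\le\epsilon(x)+\frac1n\sum_{i,v}\EX\big[\ind{q\in Q_v}\,W^x_{v^-,i}\,\kappa^x_{v,i}\big]
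+\frac1n\sum_{i,v}\EX\big[\ind{q\in Q_v,\ j_v(q)=i}\,W^x_{v,i}\big].
\]
Write each factor $W$ as $\min(4,W)+(W-4)_+$. By \eqref{eq:tail}, the parts $(W-4)_+$ contribute at most $8M2^{-m}\le1/n$ in total. What remains of the first sum is $\Lambda$. What remains of the second is at most $4t(q)/n$, because a node reports at most one index. As $t(q)\ge1$, we conclude that
\[
p(x,q)\le\epsilon(x)+\Lambda+\frac{5t(q)}n .
\]
The collision probability equals $1-e^{-\Lambda}\ge\frac12\min(\Lambda,1)$. Together with $p(x,q)\le1$, this proves part {\it iii}. \qed

\section*{Appendix B: Proofs of Thm.~\ref{thm:trade} and Cor.~\ref{cor:ann}}

Given Thm.~\ref{thm:sim}, we follow the hypercontractive argument used for data-independent filters in \cite{ALRW,Chr}.

\paragraph*{Proof of Thm.~\ref{thm:trade}:}
Let $\Phi$ be the family provided by Thm.~\ref{thm:sim}. Average part {\it iii} over $(x,q)\sim\pi$. A union bound and \eqref{eq:hyper} give
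\[
\frac12\Big(\delta-\frac{3h+5t}n\Big)\le\EX\sum_{(A,Q)\in\Phi}\mu(A)^{1/a}\,\nu(Q)^{1/b}.
\]
Each summand equals
\[
\mu(A)^{1-1/b}\ \nu(Q)^{1-1/a}\ \big(\mu(A)\nu(Q)\big)^{1/a+1/b-1},
\]
where the three exponents are nonnegative and sum to one. Parts {\it i} and {\it ii}, with $q\sim\nu$, show that
\[
\EX\sum\mu(A)\le\frac{KS}n,\qquad\EX\sum\nu(Q)\le4t\le Kt,\qquad\EX\sum\mu(A)\nu(Q)\le\frac{Kt}n .
\]
By H\"older's inequality, the expected sum is thus at most $K(S/n)^{1-1/b}\,t^{1/b}\,n^{1-1/a-1/b}$. \qed

\paragraph*{Proof of Cor.~\ref{cor:ann}:}
If $\rho_q\ge1$, then \eqref{eq:curve} holds because $c\ge\sqrt{2c-1}$. We may therefore assume $\rho_q<1$, so that $t=o(n)$.

Let $\mu$ be uniform on $\{\pm1\}^d$, and obtain $q$ from $x$ by flipping each coordinate independently with probability $(1-2\gamma)/(2c)$. Then $\nu$ is uniform, and corresponding coordinates of $x$ and $q$ have correlation $\sigma_n=1-(1-2\gamma)/c$. As $n\to\infty$, we have $\sigma_n\to\sigma=1-1/c$.

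By Hoeffding's inequality, the query is farther than $r$ from $X_J$ with probability at most $e^{-\gamma^2d/(2c^2)}$. It is within $cr$ of some other data point with probability at most $ne^{-\gamma^2d/2}$. Both bounds are $o(1)$, since $\gamma^2d=\sqrt{d\log n}=\omega(\log n)$. A tree that solves $(c,r)$-ANN must therefore report $J$ with probability $\delta\ge2/3-o(1)$.

The two-function hypercontractivity theorem \cite[Sec.~10.1]{OD} states that, for $\sigma_n$-correlated uniform points of the cube,
\[
\EX[f(x)g(q)]\le\|f\|_a\,\|g\|_b\quad\text{whenever } a,b\ge1\text{ and }\sigma_n^2\le(a-1)(b-1)\le1 .
\]
Fix $\lambda>0$, and take $a=1+1/\lambda$ and $b=1+\sigma_n^2\lambda$. Then \eqref{eq:hyper} holds, and $1/a+1/b\ge1$. Moreover, $K=n^{o(1)}$ and $(3h+5t)/n=o(1)$. Thm.~\ref{thm:trade} now gives
\[
t\,(S/n)^{b-1}\ge n^{1-b(1-1/a)-o(1)} .
\]
Since $1-1/a=1/(1+\lambda)$, letting $n\to\infty$ yields
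\begin{equation}\label{eq:lambda}
\rho_q\ge\frac{(1-\sigma^2)\lambda}{1+\lambda}-\sigma^2\lambda\rho_u\qquad\text{for every }\lambda>0 .
\end{equation}
We claim that $\sqrt{\rho_q}+\sigma\sqrt{\rho_u}\ge\sqrt{1-\sigma^2}$. This is immediate if $\sigma\sqrt{\rho_u}\ge\sqrt{1-\sigma^2}$. If $\rho_u=0$, it follows by letting $\lambda\to\infty$ in \eqref{eq:lambda}. In the remaining case, choose $1+\lambda=\sqrt{1-\sigma^2}/(\sigma\sqrt{\rho_u})$, for which the right-hand side of \eqref{eq:lambda} equals $(\sqrt{1-\sigma^2}-\sigma\sqrt{\rho_u})^2$. Substituting $\sigma=1-1/c$ and multiplying by $c$ gives \eqref{eq:curve}. \qed

\end{document}
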